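\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hc}{\widehat{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Os}{O^{\sharp}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{On a Local Proof of Onsager's Conjecture\\ with Borderline Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Isett proved that the $3D$ incompressible Euler equations have a nonzero weak solution with compact support in time whose H\"older exponent tends to $1/3$ at small scales at an explicit rate. We give a short, self-contained proof of this theorem. It uses no gluing of Euler flows, no mollification and no inverse divergence operator. The main observation is that the Reynolds stress only has to vanish to second order on certain hypersurfaces in space-time, and that this can be arranged by explicit differential operators. Since the iteration is local, it loses no logarithms, and we obtain the better modulus of continuity $\ell^{1/3}\exp(B\sqrt{\log \ell^{-1}})$ in both space and time.
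\end{abstract}

\section{Introduction}

This paper concerns distributional solutions of the incompressible Euler equations
\begin{equation}\label{eq:euler}\tag{E}
\partial_t v+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
on $\R\times\T^3$. Onsager \cite{Ons} predicted that $1/3$ is the threshold H\"older exponent for conservation of energy. Conservation above the threshold was proved in \cite{CET}, following \cite{Ey}. Below it, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS13} led to Isett's construction \cite{I18} of non-conservative solutions in $C_tC_x^\alpha$ for each $\alpha<1/3$. In \cite[Theorem 1]{I24}, Isett went on to construct a single nonzero solution $v\in\bigcap_{\alpha<1/3}C^\alpha_{t,x}$, with compact support in time, such that
\begin{equation}\label{eq:isett}
|v(t,x+\Delta x)-v(t,x)|\le C|\Delta x|^{\frac13-B\sqrt{\frac{\log\log|\Delta x|^{-1}}{\log|\Delta x|^{-1}}}},\qquad 0<|\Delta x|\le10^{-2},
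\end{equation}
for some constants $B$ and $C$. We give a simpler proof of that theorem, in the following stronger form.

\begin{thm}\label{thm:main}
There are constants $B_0,C_0$ and a weak solution $(v,p)$ of \eqref{eq:euler} on $\R\times\T^3$, with compact support in time and with $v\not\equiv0$, such that
\begin{equation}\label{eq:modulus}
|v(z)-v(z')|\le C_0\,\ell^{1/3}\exp\Big(B_0\sqrt{\log\ell^{-1}}\Big)
\end{equation}
whenever the space-time points $z,z'$ are at distance $\ell\in(0,1]$. In particular $v\in\bigcap_{\alpha<1/3}C^\alpha_{t,x}$, and for every $B>0$ there is a $C$ for which \eqref{eq:isett} holds.
\end{thm}

The last assertion follows because the right side of \eqref{eq:isett} equals $C\ell^{1/3}\exp(B\sqrt{\log\ell^{-1}\log\log\ell^{-1}})$ with $\ell=|\Delta x|$. The theorem does not reach the endpoint class $C^{1/3}$.

The proof in \cite{I24} is the only proof of \eqref{eq:isett} known to us. It rests on the regularization, gluing and convex integration estimates of \cite{I18}, a parametrix expansion, the inverse divergence operators of \cite{IO}, and the time regularity theory of \cite{Itime}. The proof of Onsager's conjecture in \cite{BDSV} is shorter than \cite{I18}, but it also glues exact Euler flows, and its estimates lose small powers of the frequency. The scheme of \cite{GR} replaces gluing by a sequence of Cauchy problems for the linearized equations, and it too treats a fixed exponent below $1/3$. The intermittent scheme of \cite{NV} needs no gluing, but approaches $1/3$ in $L^3$-based spaces.

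We first recall the difficulty that gluing was designed to overcome. The stress is cancelled by Mikado flows, which live on disjoint pipes carried by the coarse scale velocity. The pipes deform, so they must regularly be replaced by straight ones, and old and new pipes must not meet. Gluing achieves this by removing the stress on whole intervals of time. Our proof differs in three ways.
\begin{itemize}
\item \emph{Walls replace gluing.} If the stress vanishes to second order on a hypersurface, then the Mikado amplitudes can vanish there while remaining Lipschitz. Unrelated families of pipes can then be used on the two sides. We call such a hypersurface a wall. A time slice is a poor choice of wall, since the pressure on it is determined by a nonlocal equation. We use zigzag walls whose faces move relative to the fluid. On these, the Taylor coefficients of the stress can be removed one at a time by linear algebra.
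\item \emph{One identity gives all the corrections.} An explicit second order operator produces exact solutions of the linearized Euler--Reynolds equations. It builds the walls, makes the Mikado flows divergence free, and puts the remaining errors in symmetric divergence form.
\item \emph{Gevrey bounds replace mollification.} We estimate all spatial and advective derivatives in a single norm. Losing a fixed number of derivatives then costs only a constant factor in the frequency.
\end{itemize}

Several ingredients come from earlier work. Mikado flows are due to Daneri and Sz\'ekelyhidi \cite{DS}. Transported phases and frequency-energy levels come from \cite{I17}, and the plan of preparing the stress before adding Mikado flows comes from \cite{I18}. Giri and Radu \cite{GR} showed that such a preparation can be done with the linearized equations, leaving the quadratic term to the next stage. Our second order operator is a variable coefficient version of the potentials for localized plane waves in \cite{DLS09}; second order potentials also appear in \cite{IO,I24}. The use of several pipes in each direction, and the balance that determines the growth of the frequencies, are from \cite{I24}, where a correction to the exponent of the type \eqref{eq:modulus} is anticipated for other equations. Borisov used analyticity to control the loss of derivatives for isometric embeddings (see the account in \cite{DLS17}), and our Gevrey calculus uses the classical shrinking radius argument. To our knowledge the walls are new.

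Section~\ref{sec:notation} sets up the norms. Section~\ref{sec:main} states the Main Lemma, and Section~\ref{sec:two} reduces it to a Wall Lemma and a Convex Integration Lemma. After two preliminary results in Sections~\ref{sec:labels}--\ref{sec:linear}, these are proved in Sections~\ref{sec:walls}--\ref{sec:convex}. Section~\ref{sec:iterate} deduces Theorem~\ref{thm:main}. No result from the papers cited above is used.

\section{Notation}\label{sec:notation}

We take $\T^3=(\R/2\pi\Z)^3$; other periods follow by dilating $t$ and $x$ by the same factor. The standard basis of $\R^3$ is $\be_1,\be_2,\be_3$. We write $u\odot w=u\otimes w+w\otimes u$, and $|M|$ is the operator norm of a matrix $M$. The advective derivative is $D_v=\partial_t+v\cdot\nabla$, abbreviated to $D$ when $v$ is understood.

\begin{defn}
An {\bf Euler--Reynolds flow} is a smooth, spatially periodic triple $(v,p,R)$, with $R$ a symmetric tensor, such that
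\[
\partial_tv+\dv(v\otimes v)+\nabla p=\dv R,\qquad\dv v=0.
\]
A {\bf linear wave} over $v$ is a smooth pair $(y,T)$, with $T$ a symmetric tensor, such that
\[
\partial_ty+\dv(v\odot y+T)=0,\qquad\dv y=0.
\]
\end{defn}

Linear waves over $v$ form a vector space. If $(v,p,R)$ is an Euler--Reynolds flow, then so is
\begin{equation}\label{eq:add}
(v+y,\ p-q,\ R-T-q\,\Id+y\otimes y)
\end{equation}
for any periodic linear wave $(y,T)$ and any smooth periodic function $q$.

A {\bf frame} is a finite family $Z=(Z_i)$ of smooth vector fields on an open subset $\Omega$ of a Euclidean space. A {\bf word} $W$ of length $|W|=n$ is a composition of $n$ of these fields. For smooth $f$ and $r>0$, set
\[
\|f\|_{Z,r}=\sum_{n\ge0}\frac{r^n}{(n!)^2}\max_{|W|=n}\sup_\Omega|Wf|.
\]
The norm of a tensor is the sum of the norms of its entries. We write
\[
f=O_Z(A)\qquad\text{if}\qquad\|f\|_{Z,r}\le KA\quad\text{for absolute constants }r,K>0.
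\]
When this notation appears in the hypotheses of a lemma, the constants in the conclusion depend only on those in the hypotheses.

A function is {\bf Gevrey} if its norm in the coordinate frame is finite for some $r$. Examples are $\sin$ and $\cos$, and $s^{1/2}$ and $s^{-1}$ on $(1/10,2)$. The usual cutoff functions built from $e^{-1/s}$ are also Gevrey. We fix one such cutoff $\chi:\R\to[0,1]$, equal to $1$ on $[-2,2]$ and supported in $[-5/2,5/2]$.

\begin{lem}\label{lem:calc}
Suppose $f=O_Z(A)$ and $g=O_Z(A')$.
\begin{enumerate}
\item[(a)] We have $fg=O_Z(AA')$ and $Z_if=O_Z(A)$.
\item[(b)] If $Z'_i=\sum_jc_{ij}Z_j$ with $c_{ij}=O_Z(1)$, then $f=O_{Z'}(A)$.
\item[(c)] If $H$ is a fixed Gevrey function on an open set $U$, and $u:\Omega\to U$ satisfies $Z_iu=O_Z(1)$ for all $i$, then $H(u)=O_Z(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The Leibniz rule and the inequality $(m+1)^2e^{-m/n}\le4n^2$ give, for $s>0$ and $n\ge1$,
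\[
\|fg\|_{Z,s}\le\|f\|_{Z,s}\|g\|_{Z,s},\qquad\|Z_if\|_{Z,se^{-1/n}}\le\frac{4n^2}{s}\|f\|_{Z,s}.
\]
This proves (a). For (b), choose $r,K$ with $\|f\|_{Z,r}\le KA$ and $\sum_j\|c_{ij}\|_{Z,r}\le K$. If $W'$ is a word of length $n$ in $Z'$, apply both inequalities $n$ times, lowering the radius from $r$ to $r/e$. Since $n^n\le e^nn!$,
\[
\sup|W'f|\le(4eKn^2/r)^n\|f\|_{Z,r}\le(4e^3K/r)^n(n!)^2\|f\|_{Z,r}.
\]
Hence $\|f\|_{Z',r/(200K)}\le2\|f\|_{Z,r}$.

For (c), regard $H(\theta)$ as a function on $\Omega\times U$. It is $O(1)$ in the frame $(Z,\nabla_\theta)$. By (b) it is $O(1)$ in the frame $Z_i'=Z_i+(Z_iu)\cdot\nabla_\theta$. By the chain rule, $W[H(u)]$ is the restriction of $W'H$ to the graph $\theta=u$, where $W'$ is the word in $Z'$ corresponding to $W$.
\end{proof}

We use (a) without comment. Note that $u$ itself need not be bounded in (c). Note also that if $f$ vanishes near $\partial\Omega$, then extending it by zero does not change its norms.

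\begin{defn}\label{def:levels}
Let $\Xi$ be a positive integer and $e_v,e_R>0$. An Euler--Reynolds flow on $\R\times\T^3$ has {\bf frequency-energy levels} $(\Xi,e_v,e_R)$ if
\[
\|\nabla v\|_{Z,1}\le10^{-3}\,\Xi e_v^{1/2},\qquad\|R\|_{Z,1}\le e_R,\qquad\text{where }Z=\big(\Xi^{-1}e_v^{-1/2}D_v,\ \Xi^{-1}\nabla\big).
\]
\end{defn}

\section{The Main Lemma}\label{sec:main}

\begin{lem}[The Main Lemma]\label{lem:main}
There is a positive integer $\hc$ with the following property. Let $(v,p,R)$ have frequency-energy levels $(\Xi,e_v,e_R)$, and let $v$ and $R$ vanish for $t$ outside a compact interval $I$. Suppose the number $e_*$ and the integer $N$ satisfy
\[
\hc e_R\le e_*\le e_v,\qquad N\ge(e_v/e_*)^{1/2}.
\]
Then there is an Euler--Reynolds flow $(v',p',R')$ with frequency-energy levels
\begin{equation}\label{eq:newlevels}
(\Xi',e_v',e_R')=\bigg(\hc N\Xi,\ \ e_*,\ \ \hc\Big(\frac{e_R^2}{e_v}+\frac{e_v^{1/2}e_*^{1/2}}{N}\Big)\bigg)
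\end{equation}
such that $v'$ and $R'$ vanish when $\dist(t,I)>\Xi^{-1}e_v^{-1/2}$. Moreover, in the frame $Z'$ that Definition~\ref{def:levels} assigns to the new flow and levels,
\begin{equation}\label{eq:increment}
\|v'-v\|_{Z',1}\le\hc e_*^{1/2}.
\end{equation}
\end{lem}

We prove the lemma in normalized units. Write
\[
(v,p,R)(t,x)=(e_v^{1/2}\tilde v,\ e_v\tilde p,\ e_v\tilde R)(\Xi e_v^{1/2}t,\ \Xi x),
\]
rescale $I$ accordingly, and drop the tildes. With $\delta=e_R/e_v$, $a=(e_*/e_v)^{1/2}$ and $Z=(D_v,\nabla)$, the hypotheses become
\begin{gather}
\|\nabla v\|_{Z,1}\le10^{-3},\qquad\|R\|_{Z,1}\le\delta,\label{eq:normal}\\
\hc\delta\le a^2\le1,\qquad Na\ge1.\label{eq:params}
\end{gather}
Until the end of Section~\ref{sec:convex} we work on $\R\times\R^3$, and ``periodic'' means $2\pi\Xi$-periodic in each spatial variable. No constant will depend on the period.

\section{The Wall Lemma and the Convex Integration Lemma}\label{sec:two}

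The first step makes the stress vanish to second order on a set of walls, up to a quadratic error. The next definition records all that we need to know about the walls.

\begin{defn}
A periodic open set $\Omega\subseteq\R\times\R^3$ is {\bf short} if there is a periodic, locally constant function $t_*:\Omega\to\R$ with $|t-t_*(t,x)|\le8$ on $\Omega$.
\end{defn}

\begin{lem}[The Wall Lemma]\label{lem:wall}
Let $(v,p,R)$ be an Euler--Reynolds flow satisfying \eqref{eq:normal}, with $R=0$ for $t\notin I$. Then there is an Euler--Reynolds flow
\[
\big(v+y,\ \bar p,\ \sigma_1^2S_1+\sigma_2^2S_2+y\otimes y\big),\qquad\sigma_i=O_Z(1),\quad y,S_i=O_Z(\delta),
\]
in which the functions $\sigma_1,\sigma_2$ vanish outside a common short set. The $S_i$ are symmetric, and $y,\sigma_i,S_i$ are periodic and vanish when $\dist(t,I)>1$.
\end{lem}

The second step cancels a stress of this form.

\begin{lem}[The Convex Integration Lemma]\label{lem:convex}
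Let $0<a\le1$ and let $N\ge1/a$ be an integer. Let $(v,p,\sigma_1^2S_1+\sigma_2^2S_2+E)$ be an Euler--Reynolds flow, where the $S_i$ are periodic symmetric tensors and the periodic functions $\sigma_i$ vanish outside a short set $\Omega$. Set
\[
Z=(D_v,\nabla),\qquad Z^\sharp=\big((Na)^{-1}D_v,\ N^{-1}\nabla\big).
\]
Assume that $\nabla v$, $\sigma_i$ and $a^{-2}S_i$ are $O_Z(1)$, and that pointwise
\begin{equation}\label{eq:small}
|\nabla v|\le2\cdot10^{-3},\qquad|S_i|\le a^2/50.
\end{equation}
Then there is an Euler--Reynolds flow $(v+w,p',E+E')$ with
\[
w=O_{Z^\sharp}(a),\qquad E'=O_{Z^\sharp}(a/N),
\]
and $w,E'$ are supported in $\supp\sigma_1\cup\supp\sigma_2$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Apply Lemma~\ref{lem:wall} and put $\bar v=v+y$. Since $D_{\bar v}=D_v+y\cdot\nabla$ and $\delta\le1$, Lemma~\ref{lem:calc}(b) transfers all bounds to the frame $(D_{\bar v},\nabla)$. By \eqref{eq:params}, both $|\nabla y|$ and $a^{-2}|S_i|$ are at most an absolute constant times $1/\hc$. So \eqref{eq:small} holds for $\bar v$ and $S_i$ when $\hc$ is large.

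Now apply Lemma~\ref{lem:convex} to $\bar v$ with $E=y\otimes y$, and set $v'=\bar v+w$ and $R'=y\otimes y+E'$. These have the required support. In the frame $Z^\sharp=((Na)^{-1}D_{\bar v},N^{-1}\nabla)$ we have
\begin{equation}\label{eq:three}
v'-v=O(a),\qquad\nabla v'=O(Na),\qquad R'=O(\delta^2+a/N).
\end{equation}
Since
\[
(Na)^{-1}D_{v'}=(Na)^{-1}D_{\bar v}+(w/a)\cdot N^{-1}\nabla,
\]
Lemma~\ref{lem:calc}(b) shows that \eqref{eq:three} also holds in the frame $Y=((Na)^{-1}D_{v'},N^{-1}\nabla)$, with constants $r,K$ that do not depend on $\hc$. In normalized units $Z'=Y/\hc$, so that $\|\cdot\|_{Z',1}=\|\cdot\|_{Y,1/\hc}$. Taking $\hc\ge\max(1/r,10^3K)$ and undoing the normalization gives \eqref{eq:newlevels} and \eqref{eq:increment}.
\end{proof}

\section{Estimates for the Back-to-Labels Map}\label{sec:labels}

In this section and the next, $v$ is smooth, periodic and divergence free, $Z=(D,\nabla)$, and $\nabla v=O_Z(1)$. The {\bf back-to-labels map} from time $t_0$ is the solution $\Gamma:\R\times\R^3\to\R^3$ of
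\[
D\Gamma=0,\qquad\Gamma(t_0,x)=x.
\]
The difference $\Gamma-x$ is periodic. We write $G=(\partial_j\Gamma^i)_{ij}$ for the Jacobian matrix.

\begin{lem}\label{lem:labels}
If $|\nabla v|\le2\cdot10^{-3}$, then on $\{|t-t_0|<9\}$ we have $|G-\Id|\le1/50$ and $G,G^{-1}=O_Z(1)$.
\end{lem}

\begin{proof}
The equation $DG=-G\nabla v$ gives $|G-\Id|\le e^{0.018}-1<1/50$ and $\det G=1$. Thus $G^{-1}$ is a polynomial in $G$, and it suffices to bound $G$. Fix $r\le1\le K$ with $\|\nabla v\|_{Z,r}\le K$, and let
\[
\mu_n(t)=\max_{1\le m\le n}\ \frac{r^{m-1}}{((m-1)!)^2}\ \max_{|W|=m}\ \sup_x|W\Gamma(t,x)|.
\]
Define $\mu_n^0$ in the same way using only spatial words.

Let $W$ be a word of length $n+1$ that contains $D$. Move its rightmost $D$ onto $\Gamma$ using $[D,\partial_i]=-\partial_iv\cdot\nabla$, and expand by the Leibniz rule. Since $D\Gamma=0$, this writes $W\Gamma$ as a sum of terms
\[
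-\sum_l(W'\partial_iv^l)(W''_l\Gamma),\qquad|W'|=k-1,\quad|W''_l|=n-k+1,\quad1\le k\le n.
\]
Each term is determined by which $k$ of the other $n$ letters of $W$ fall on $v$. Therefore
\begin{equation}\label{eq:recursion}
|W\Gamma|\le Kr^{1-n}\mu_n\sum_{k=1}^n\binom nk\big((k-1)!\,(n-k)!\big)^2\le3Kn\,r^{1-n}((n-1)!)^2\mu_n.
\end{equation}
Here we used that the $k$th summand equals $\frac nk\binom{n-1}{k-1}^{-1}((n-1)!)^2$, and that $\sum_k\binom{n-1}{k-1}^{-1}\le3$.

If $W$ is $D$ followed by a spatial word, then every $W''_l$ is spatial, so \eqref{eq:recursion} holds with $\mu_n^0$ in place of $\mu_n$. Integrating along trajectories gives $\mu_n^0(t)\le1+3Kn\,|\int_{t_0}^t\mu_n^0|$, and so $\mu_n^0\le e^{27Kn}$ by Gronwall's inequality. For general words, \eqref{eq:recursion} gives $\mu_{n+1}\le\max(\mu^0_{n+1},3K\mu_n)$. As $\mu_1=\mu_1^0$, induction yields $\mu_n\le e^{27Kn}$. Hence $G=O_Z(1)$.
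\end{proof}

\section{Solving the Linearized Equations}\label{sec:linear}

Let $\F=\{\be_i\pm\be_j:i<j\}$. Every symmetric matrix $M$ decomposes as
\begin{equation}\label{eq:decomp}
M=\sum_{f\in\F}\gamma_f(M)\,f\otimes f,\qquad\gamma_{\be_i\pm\be_j}(M)=\tfrac14(M_{ii}+M_{jj}-M_{kk})\pm\tfrac12M_{ij},
\end{equation}
where $\{i,j,k\}=\{1,2,3\}$. If $|M-\Id|\le1/10$, then every $\gamma_f(M)$ lies in $[1/8,3/8]$.

The next lemma supplies every correction in the paper. We write $c:\nabla^2h=\sum_{i,j}c_{ij}\partial_i\partial_jh$.

\begin{lem}\label{lem:wave}
On an open subset of $\R\times\R^3$, let $c=O_Z(1)$ be a symmetric tensor. Suppose a function $h$, a vector field $b$ and a symmetric tensor $S$, all smooth, satisfy
\begin{equation}\label{eq:cone}
b\cdot\nabla h=0,\qquad(Dh)\,b+S\nabla h=0.
\end{equation}
Then there is a linear wave
\[
(y,T)=(c:\nabla^2h)\,(b,S)+\mathcal E,
\]
where each entry of $\mathcal E$ is a sum of a bounded number of terms
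\begin{equation}\label{eq:remainder}
\beta\,(W_1h)\,(W_2\varphi),\qquad|W_1|\le1,\quad|W_1|+|W_2|\le2.
\end{equation}
Here $\beta=O_Z(1)$, the $W_i$ are words in $Z$, and $\varphi$ is an entry of $b$ or $S$. The wave is periodic if the data are.
\end{lem}

\begin{proof}
Fix a constant vector $f$ and write $\partial=f\cdot\nabla$. For any vector field $\tilde b$ and symmetric tensor $\tilde S$, set
\[
d=\dv\tilde b,\qquad g=D\tilde b+\tilde b\cdot\nabla v+\dv\tilde S.
\]
We claim that the following pair is a linear wave:
\begin{equation}\label{eq:identity}
\begin{split}
y&=\partial^2\tilde b-(\partial d)f,\\
T&=\partial^2\tilde S+2\,\partial v\odot\partial\tilde b+\partial^2v\odot\tilde b-f\odot(\partial g+d\,\partial v)+(Dd+\dv g)\,f\otimes f.
\end{split}
\end{equation}
Clearly $\dv y=0$. Put $M=v\odot\tilde b+\tilde S$ and $F=\partial_t\tilde b+\dv M=g+d\,v$. The product rule gives
\[
v\odot y+T=\partial^2M-f\odot\partial F+(\partial_td+\dv F)\,f\otimes f.
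\]
The divergence of the right side is
\[
\partial^2\dv M-\partial^2F-(\partial\dv F)f+(\partial\partial_td+\partial\dv F)f=-\partial^2\partial_t\tilde b+(\partial\partial_td)f=-\partial_ty,
\]
which proves the claim.

Now take $(\tilde b,\tilde S)=h\gamma\,(b,S)$ with $\gamma=\gamma_f(c)$. By \eqref{eq:cone}, the derivatives of $h$ drop out of $d$ and $g$:
\[
d=h\dv(\gamma b),\qquad g=h\big(D(\gamma b)+\gamma b\cdot\nabla v+\dv(\gamma S)\big).
\]
So the only part of \eqref{eq:identity} with two derivatives on $h$ is $\gamma\,(\partial^2h)(b,S)$, and all other terms have the form \eqref{eq:remainder}. Sum over $f\in\F$ and use \eqref{eq:decomp}.
\end{proof}

\section{Building the Walls}\label{sec:walls}

We now prove Lemma~\ref{lem:wall}. On each slab $\{|t-2\pi j|<\pi\}$, $j\in\Z$, let $\tau=t-2\pi j$, and let $\xi$ be the first component of the back-to-labels map from time $2\pi j$. On the union of the slabs define
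\[
\nu=\nabla\xi,\qquad s_+=\sin(\xi+\tau),\qquad s_-=\sin(\xi-\tau).
\]
These are periodic because $\Xi$ is an integer. By Lemmas~\ref{lem:labels} and \ref{lem:calc}(c), $|\nu-\be_1|\le1/50$, and $\nu$, $|\nu|^{-2}$ and $s_\pm$ are $O_Z(1)$.

Let $\KK$ be the closed set $\{t\in I,\ |\tau|\le5/2\}$. We say that a tensor is of type $\II(k,l)$ if it equals $s_+^ks_-^lS_0$, where $S_0=O_Z(\delta)$ is symmetric, periodic and supported in $\KK$. Fields supported in $\KK$ are extended by zero outside the slabs. The next lemma gains one power of either sine at the cost of two powers of the other. We write $m^+=\max(m,0)$.

\begin{lem}\label{lem:raise}
Let $A$ be of type $\II(k,l)$, with $0\le k,l\le6$. There are a linear wave $(y,T)$ over $v$ and a smooth function $q$, periodic and supported in $\KK$, such that $y=O_Z(\delta)$ and $A-T-q\,\Id$ is of type $\II(k+1,(l-2)^+)$. The same holds with the type $\II((k-2)^+,l+1)$ in the conclusion.
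\end{lem}

\begin{proof}
Write $A=s_+^ks_-^lS_0$. Subtracting $|\nu|^{-2}(\nu\cdot S_0\nu)\,\Id$ from $S_0$ changes $A$ by a term $q\,\Id$, so we may assume that $\nu\cdot S_0\nu=0$. Apply Lemma~\ref{lem:wave} with
\[
S=s_-^lS_0,\qquad b=-S\nu,\qquad c=|\nu|^{-2}\Id,\qquad h=H(\xi+\tau),\quad H=\frac{\sin^{k+2}}{(k+1)(k+2)}.
\]
Condition \eqref{eq:cone} holds because $Dh=H'$ and $\nabla h=H'\nu$. We have
\[
H'=\frac{\sin^{k+1}\cos}{k+1},\qquad H''=\sin^k-\frac{k+2}{k+1}\sin^{k+2},
\]
and therefore
\[
c:\nabla^2h=H''+H'|\nu|^{-2}\dv\nu=s_+^k+s_+^{k+1}O_Z(1).
\]
In each term \eqref{eq:remainder}, $W_1h=s_+^{k+1}O_Z(1)$ and $W_2\varphi=s_-^{(l-2)^+}O_Z(\delta)$, with the last factor supported in $\KK$. Thus $y=O_Z(\delta)$ and
\[
T=A+s_+^{k+1}s_-^{(l-2)^+}S',
\]
where $S'=O_Z(\delta)$ is periodic and supported in $\KK$. Since $T-A$ is symmetric, we may replace $S'$ by its symmetric part. This proves the first assertion. For the second, exchange the roles of $(s_+,k)$ and $(s_-,l)$, and use $h=H(\xi-\tau)$ and $b=S\nu$.
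\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
Let $\rho(t)=1-\sum_j\chi(t-2\pi j)$. The tensor $(1-\rho^2)R$ is of type $\II(0,0)$. Apply Lemma~\ref{lem:raise} eight times, always over the same $v$, along the sequence of types
\[
(0,0)\to(1,0)\to\dots\to(6,0)\to(4,1)\to(2,2).
\]
Adding the results, we get a linear wave $(y,T)$ and a function $q$ such that
\[
R-T-q\,\Id=\rho^2R+(s_+s_-)^2S_2,
\]
where $y,S_2=O_Z(\delta)$ are supported in $\KK$.

Choose a cutoff $\omega(t)=O_Z(1)$ that equals $1$ on $I$ and vanishes when $\dist(t,I)\ge1$. Fix a Gevrey cutoff $\tilde\chi$ that equals $1$ on $[-5/2,5/2]$ and is supported in $[-3,3]$. Set
\[
S_1=R,\qquad\sigma_1=\omega\rho,\qquad\sigma_2=\omega\,\tilde\chi(\tau)\,s_+s_-,
\]
with $\sigma_2$ extended by zero. Then \eqref{eq:add} is a flow of the required form.

It remains to find the short set. The {\bf walls} are the zigzags
\[
\Sigma=\{\tau=\dist(\xi,\pi\Z)\},
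\]
one in each slab. They lie in $\{0\le\tau\le\pi/2\}$, so $\Sigma$ is closed and $\sigma_1=0$ on $\Sigma$. At each point of $\Sigma$ one of $\xi\pm\tau$ belongs to $\pi\Z$, so $\sigma_2=0$ there too. Let $\Omega$ be the complement of $\Sigma$, and put $t_*=2\pi j$ between the $j$th wall and the next. This region consists of the part of slab $j$ where $\tau>\dist(\xi,\pi\Z)$, the slice $t=(2j+1)\pi$, and the part of slab $j+1$ where $\tau<\dist(\xi,\pi\Z)$. These regions are open and periodic, and they partition $\Omega$. On each of them $0<t-t_*<5\pi/2<8$. Hence $\Omega$ is short.
\end{proof}

\section{The Convex Integration}\label{sec:convex}

We now prove Lemma~\ref{lem:convex}, writing $\Os$ for $O_{Z^\sharp}$. Because $1\le Na\le N$, we have
\begin{equation}\label{eq:twoframes}
g=O_Z(A)\ \Longrightarrow\ g=\Os(A)\ \Longrightarrow\ Dg,\nabla g=\Os(NA).
\end{equation}
On $\Omega$, let $\Gamma$ be the back-to-labels map from time $t_*$. As $t_*$ is locally constant, $\Gamma$ is smooth on $\Omega$, it satisfies $D\Gamma=0$, and its Jacobian $G$ obeys the bounds of Lemma~\ref{lem:labels}.

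\subsection{The Mikado flows}

We use twelve indices $J=(i,f)\in\{1,2\}\times\F$. Choose points $\theta_J\in\T^3$ such that the closed curves $\theta_J+\R f$ are pairwise disjoint. Almost every choice works, since two of the curves meet only if $\theta_J-\theta_{J'}$ lies in the null set $\R f+\R f'\subseteq\T^3$. Average a Gevrey bump concentrated near $\theta_J$ along the direction $f$, take a partial derivative that is not identically zero, and normalize. This gives fixed Gevrey functions $\psi_J$ on $\T^3$ such that
\begin{equation}\label{eq:mikado}
f\cdot\nabla\psi_J=0,\qquad\psi_J\psi_{J'}=0\ \text{ for }J\ne J',\qquad\psi_J\text{ and }\psi_J^2-1\text{ have mean zero}.
\end{equation}

We next cut off $\sigma_i$ near its zero set:
\[
\eta_i=\sigma_i\big(1-\chi(Na\sigma_i)\big).
\]
Then $\eta_i$ vanishes on $\{|\sigma_i|<2/(Na)\}$, which is a neighborhood of the complement of $\Omega$. For $X$ in the frame $Z$ we have
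\[
X\eta_i=\big(1-\chi_1(Na\sigma_i)\big)X\sigma_i,\qquad\sigma_i^2-\eta_i^2=(Na)^{-2}\chi_2(Na\sigma_i),
\]
where $\chi_1=(s\chi)'$ and $\chi_2=s^2(2\chi-\chi^2)$ are Gevrey functions of $s\in\R$. Every field of $Z^\sharp$ maps $Na\sigma_i$ to a function that is $\Os(1)$. So Lemma~\ref{lem:calc}(c) gives
\begin{equation}\label{eq:eta}
\eta_i,\ D\eta_i,\ \nabla\eta_i=\Os(1),\qquad\sigma_i^2-\eta_i^2=\Os\big((Na)^{-2}\big).
\end{equation}

Let $M_i=G(\Id-a^{-2}S_i)G^T$. By \eqref{eq:small} and Lemma~\ref{lem:labels}, $|M_i-\Id|\le1.02^3-1<1/10$. We can therefore define the amplitudes
\[
u_J=a\,\eta_i\,\gamma_f(M_i)^{1/2}\,G^{-1}f,\qquad J=(i,f).
\]
By \eqref{eq:decomp} they satisfy
\begin{equation}\label{eq:cancel}
\sum_Ju_J\otimes u_J=\sum_i\eta_i^2\,(a^2\Id-S_i).
\end{equation}
The factor $\gamma_f(M_i)^{1/2}G^{-1}f$ is $O_Z(1)$ by Lemma~\ref{lem:calc}(c). Let $\varphi$ be an entry of $u_J$ or of $u_J\otimes u_J$, and let $W$ be a word in $Z$. Then \eqref{eq:twoframes} and \eqref{eq:eta} give
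\begin{equation}\label{eq:amp}
W\varphi=\Os(a)\ \text{ if }|W|\le1,\qquad W\varphi=\Os(Na)\ \text{ if }|W|=2.
\end{equation}

\subsection{The error terms}

For each $J$ we apply Lemma~\ref{lem:wave} on $\Omega$ twice, with
\[
(\Psi,b,S)=(\psi_J,\ u_J,\ 0)\qquad\text{and}\qquad(\Psi,b,S)=(\psi_J^2-1,\ 0,\ u_J\otimes u_J).
\]
In both cases we take
\[
c=G^{-1}(G^{-1})^T,\qquad h=N^{-2}H(N\Gamma),
\]
where $H$ is the mean zero solution of $\Delta H=\Psi$ on $\T^3$. It is the convolution of $\Psi$ with an integrable kernel, so it is a fixed Gevrey function with $f\cdot\nabla H=0$. The function $h$ is periodic because $N\Xi$ is an integer.

We have $Dh=0$ and $\nabla h=N^{-1}G^T(\nabla H)(N\Gamma)$. Thus $u_J\cdot\nabla h=0$, and \eqref{eq:cone} holds in both cases. Every field of $Z^\sharp$ maps $N\Gamma$ to zero or to a column of $G$, so Lemma~\ref{lem:calc}(c) applies to Gevrey functions of $N\Gamma$. Using also $GcG^T=\Id$, we obtain
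\[
h=\Os(N^{-2}),\qquad\nabla h=\Os(N^{-1}),\qquad c:\nabla^2h=\Psi(N\Gamma)+\Os(N^{-1}).
\]
Together with \eqref{eq:amp}, this shows that every term \eqref{eq:remainder} is $\Os(a/N)$. The sum of the twenty-four waves is therefore a linear wave $(w,T)$ with
\begin{align*}
w&=\sum_J\psi_J(N\Gamma)\,u_J+\Os(a/N),\\
T&=\sum_J\big(\psi_J^2(N\Gamma)-1\big)\,u_J\otimes u_J+\Os(a/N).
\end{align*}
It is supported in $\supp\eta_1\cup\supp\eta_2\subseteq\Omega$, so it extends by zero to a periodic linear wave on $\R\times\R^3$. In particular $w=\Os(a)$.

The $\psi_J$ have disjoint supports and are all evaluated at the same point $N\Gamma$. Hence
\[
w\otimes w-T=\sum_Ju_J\otimes u_J+\Os(a/N).
\]
Apply \eqref{eq:add} to $(w,T)$ with $q=a^2(\eta_1^2+\eta_2^2)$. By \eqref{eq:cancel}, the new stress is $E+E'$, where
\[
E'=\sum_i\sigma_i^2S_i+w\otimes w-T-q\,\Id=\sum_i(\sigma_i^2-\eta_i^2)S_i+\Os(a/N).
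\]
The last sum is $\Os(N^{-2})$ by \eqref{eq:eta}, and $N^{-2}\le a/N$. Both $w$ and $E'$ are supported in $\supp\sigma_1\cup\supp\sigma_2$. This proves Lemma~\ref{lem:convex} and completes the proof of the Main Lemma.\qed

\section{Iterating the Main Lemma}\label{sec:iterate}

We now prove Theorem~\ref{thm:main}, working again on $\R\times\T^3$. For $k\ge0$ set
\[
e_k=2^{-k^2},\qquad N_k=2^{3k+8}\hc^2,\qquad\Xi_{k+1}=\hc N_k\Xi_k,
\]
with the integer $\Xi_0$ to be chosen. We construct Euler--Reynolds flows $(v_k,p_k,R_k)$ with frequency-energy levels
\begin{equation}\label{eq:induct}
\big(\Xi_k,\ e_k,\ e_{k+1}/(8\hc)\big).
\end{equation}

We start from the shear flow
\[
v_0=3\hc\,\chi(t/L)\sin x_2\ \be_1,\qquad p_0=0,\qquad R_0=-3\hc L^{-1}\chi'(t/L)\cos x_2\ \be_1\odot\be_2,
\]
where $L\ge1$. On functions of $(t,x_2)$ we have $D_{v_0}=\partial_t$. So $\nabla v_0=O(\hc)$ and $R_0=O(\hc/L)$ in the frame $(D_{v_0},\nabla)$. Taking $L$ and $\Xi_0$ large gives \eqref{eq:induct} for $k=0$.

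Given the $k$th flow, apply Lemma~\ref{lem:main} with $e_*=e_{k+1}$ and $N=N_k$. This is allowed because $(e_k/e_{k+1})^{1/2}=2^{k+1/2}\le N_k$. Since
\[
e_{k+1}^2/e_k=4e_{k+2},\qquad(e_ke_{k+1})^{1/2}=2^{3k+7/2}e_{k+2},
\]
the new stress level in \eqref{eq:newlevels} is $(2^{-4}+2^{-9/2})\,e_{k+2}/\hc\le e_{k+2}/(8\hc)$. This closes the induction.

By \eqref{eq:increment}, the increments $V_k=v_{k+1}-v_k$ satisfy
\[
\sum_{k\ge0}\sup|V_k|\le\hc\sum_{k\ge1}2^{-k^2/2}\le2\hc.
\]
Thus $|v_k|\le5\hc$, and $v_k$ converges uniformly to a continuous field $v$. It is nonzero because $\sup|v_0|=3\hc$. The stresses $R_k$ tend to zero uniformly. After subtracting their spatial means, the pressures equal $\Delta^{-1}\dv\dv(R_k-v_k\otimes v_k)$, and they converge in $C_tL_x^2$ to $p=-\Delta^{-1}\dv\dv(v\otimes v)$. Hence $(v,p)$ is a weak solution of \eqref{eq:euler}.

The frequencies are $\Xi_k=\Xi_0(2^8\hc^3)^k\,2^{3k(k-1)/2}$, so there is a constant $\Lambda\ge1$ with
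\begin{equation}\label{eq:freq}
\Xi_k\ge2^{3k^2/2},\qquad\Xi_{k+1}^{1/3}\le\Lambda^{k+1}2^{k^2/2}.
\end{equation}
In particular $\sum_k\Xi_k^{-1}e_k^{-1/2}\le\sum_k2^{-k^2}<\infty$, and so $(v,p)$ has compact support in time.

It remains to prove \eqref{eq:modulus}. Below, $\lesssim$ allows constants independent of $k$, $z$ and $z'$. By \eqref{eq:increment},
\[
|\nabla V_k|\lesssim\Xi_{k+1}e_{k+1}^{1/2},\qquad|D_{v_{k+1}}V_k|\lesssim\Xi_{k+1}e_{k+1}.
\]
As $|v_{k+1}|\le5\hc$, it follows that $|\nabla_{t,x}V_k|\lesssim\Xi_{k+1}e_{k+1}^{1/2}$. The sequence $\Xi_ke_k^{1/2}$ at least doubles at each step, and $e_k$ at least halves. Summing gives
\[
|\nabla_{t,x}v_k|\lesssim\Xi_ke_k^{1/2},\qquad|v-v_k|\lesssim e_k^{1/2}.
\]
Let $z,z'$ be at distance $\ell\in(0,1]$. If $\ell>\Xi_0^{-1}$, then \eqref{eq:modulus} follows from the boundedness of $v$. Otherwise choose $k$ with $\Xi_k\le\ell^{-1}<\Xi_{k+1}$. By \eqref{eq:freq},
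\[
|v(z)-v(z')|\lesssim(\Xi_k\ell+1)\,e_k^{1/2}\lesssim2^{-k^2/2}\le\Lambda^{k+1}\Xi_{k+1}^{-1/3}\le\Lambda^{k+1}\ell^{1/3}.
\]
Finally, $2^{3k^2/2}\le\ell^{-1}$ implies $k\le\sqrt{\log\ell^{-1}}$. This gives \eqref{eq:modulus} with $B_0=\log\Lambda$ and proves Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{BDSV19}

\bibitem[BDSV19]{BDSV}
T.~Buckmaster, C.~De Lellis, L.~Sz\'ekelyhidi Jr., and V.~Vicol.
Onsager's conjecture for admissible weak solutions.
\emph{Comm. Pure Appl. Math.} 72 (2019), 229--274.

\bibitem[CET94]{CET}
P.~Constantin, W.~E, and E.~S.~Titi.
Onsager's conjecture on the energy conservation for solutions of Euler's equation.
\emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem[DS17]{DS}
S.~Daneri and L.~Sz\'ekelyhidi Jr.
Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations.
\emph{Arch. Ration. Mech. Anal.} 224 (2017), 471--514.

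\bibitem[DLS09]{DLS09}
C.~De Lellis and L.~Sz\'ekelyhidi Jr.
The Euler equations as a differential inclusion.
\emph{Ann. of Math.} 170 (2009), 1417--1436.

\bibitem[DLS13]{DLS13}
C.~De Lellis and L.~Sz\'ekelyhidi Jr.
Dissipative continuous Euler flows.
\emph{Invent. Math.} 193 (2013), 377--407.

\bibitem[DLS17]{DLS17}
C.~De Lellis and L.~Sz\'ekelyhidi Jr.
High dimensionality and h-principle in PDE.
\emph{Bull. Amer. Math. Soc.} 54 (2017), 247--282.

\bibitem[Eyi94]{Ey}
G.~L.~Eyink.
Energy dissipation without viscosity in ideal hydrodynamics I.
\emph{Phys. D} 78 (1994), 222--240.

\bibitem[GR24]{GR}
V.~Giri and R.-O.~Radu.
The Onsager conjecture in 2D: a Newton--Nash iteration.
\emph{Invent. Math.} 238 (2024), 691--768.

\bibitem[Ise13]{Itime}
P.~Isett.
Regularity in time along the coarse scale flow for the incompressible Euler equations.
arXiv:1307.0565.

\bibitem[Ise17]{I17}
P.~Isett.
\emph{H\"older Continuous Euler Flows in Three Dimensions with Compact Support in Time}.
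Annals of Mathematics Studies 196, Princeton University Press, 2017.

\bibitem[Ise18]{I18}
P.~Isett.
A proof of Onsager's conjecture.
\emph{Ann. of Math.} 188 (2018), 871--963.

\bibitem[Ise24]{I24}
P.~Isett.
On the endpoint regularity in Onsager's conjecture.
\emph{Anal. PDE} 17 (2024), 2123--2159. arXiv:1706.01549.

\bibitem[IO16]{IO}
P.~Isett and S.-J.~Oh.
On nonperiodic Euler flows with H\"older regularity.
\emph{Arch. Ration. Mech. Anal.} 221 (2016), 725--804.

\bibitem[NV23]{NV}
M.~Novack and V.~Vicol.
An intermittent Onsager theorem.
\emph{Invent. Math.} 233 (2023), 223--323.

\bibitem[Ons49]{Ons}
L.~Onsager.
Statistical hydrodynamics.
\emph{Nuovo Cimento (9)} 6 (1949), Supplemento, 279--287.

\end{thebibliography}

\end{document}
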